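\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\aclm}{\operatorname{acl}_{\mathcal M}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\CM}{\mathcal M}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}

\title{A Short Proof of Zilber's Trichotomy for Definable Relics of ACVF}
\author{Claude}
\date{Autonomous unpublished manuscript}

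\begin{document}

\begin{abstract}
Castle, Hasson and Ye proved that a non-locally modular strongly minimal structure definable in an algebraically closed valued field $K$ interprets a copy of $K$. We give a short proof, valid in all characteristics. One count of intersection points shows that Morley rank in the structure cannot rise under specialization at generic coordinates, and that it drops when two coordinates collide. Hartshorne's connectedness theorem then forces the universe to have dimension one, and the field is read off from the chain rule. No auxiliary group is constructed, and no analytic function theory is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to give a short proof of the main theorem of Castle, Hasson and Ye \cite{CHY}:

\begin{introtheorem}\label{T: main}
Let $\CK=(K,+,\cdot,v)$ be an algebraically closed valued field, and let $\CM=(M,\dots)$ be a strongly minimal definable $\CK$-relic which is not locally modular. Then $\dim M=1$, and $\CM$ interprets a field $F$ which is $\CK$-definably isomorphic to $K$. The structure induced on $F$ by $\CM$ is that of a pure field.
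\end{introtheorem}

Here a \emph{definable $\CK$-relic} is a structure whose universe is a $\CK$-definable subset of some $K^m$, and whose definable sets are all $\CK$-definable. The valuation is non-trivial, and the characteristics of $K$ and of its residue field are arbitrary. Forgetting the valuation gives Zilber's Restricted Trichotomy:

\begin{cor}
A non-locally modular strongly minimal structure interpretable in an algebraically closed field $K$ interprets a field definably isomorphic to $K$.
\end{cor}

Special cases of the corollary are due to Marker and Pillay \cite{MP} and to Rabinovich \cite{Rab}. Hasson and Sustretov \cite{HS} proved it for structures living on a curve, and Castle \cite{Cas} proved it in characteristic zero. The valued version was conjectured by Kowalski and Randriambololona \cite{KR}, who treated expansions of $(K,+)$ in characteristic zero.

The only proof of Theorem \ref{T: main} known to us has three parts. The first is the detection of closure points in \cite[\S 8]{Cas}, which \cite{CHY} transports to an axiomatic class of topological structures. The second, occupying much of \cite{CHY}, verifies those axioms for ACVF, proves a topological form of purity of ramification, and builds a group from higher order slopes. The third is the trichotomy for group relics of Hasson, Onshuus and Pinzon \cite{HOP}, which turns that group into a field.

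We use no result from these papers. Apart from textbook model theory and algebraic geometry, we quote Hartshorne's connectedness theorem (Fact \ref{F: Hartshorne}) and Hrushovski's field configuration (Fact \ref{F: configuration}). Once the field has been built, we identify it using the classification of fields interpretable in ACVF (Fact \ref{F: fields}). We do not reprove the axiomatic results of \cite{CHY}, or its results on imaginary sorts.

\subsection{Strategy of proof}
The outline is Castle's \cite{Cas}: detect closure points, deduce that $\dim M=1$ and that tangency is visible to $\CM$, and build a configuration out of slopes. We also take from him the notion of coherence. The savings are in how each step is done.

Section \ref{S: infinitesimal} replaces the topology by specializations, in the spirit of Hrushovski and Zilber \cite{HZ}. A point that specializes to a generic point of its own Zariski locus has the same ACVF-type as that point. This is all that the construction needs to know about the valuation.

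Section \ref{S: closures} proves a version of the weak detection of closures of \cite{Cas,CHY}. Counting intersections with a moving curve in order to detect a closure point goes back to Peterzil and Starchenko \cite{PS} (see also \cite{EHP}), and our test curves are a variant of Castle's. We count realizations of complete types rather than points of definable sets, and we parametrize the test curves by an extra coordinate. This removes the induction on rank, the families of large rank, and the reductions to general position.

Section \ref{S: dimension} shows that $\dim M=1$. As in \cite{Cas}, the point is to find a degeneration of codimension one. We get it from Hartshorne's theorem, which is insensitive to inseparability, rather than from purity of ramification.

Section \ref{S: slopes} codes slopes by canonical bases, an idea from \cite[\S 7]{CHY}. We need only first order slopes. Section \ref{S: field} builds the field. In positive characteristic, all curves of a family may have the same slope at a point. The known remedy is to subtract two of the curves inside a group \cite{HS,HOP}, which is why a group had to be built first. We get the same effect by using the parameter of one curve as a coordinate along another. Nine slopes then form a field configuration. One-step constructions of the field appear in \cite{Rab}, and in characteristic zero in \cite{Cas}, where a ternary relation stands in for addition; see also \cite{CH}.

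\section{Preliminaries}

\begin{assumption}\label{A: setting}
\textbf{Until Section \ref{S: main}, $\CK$ is an $\aleph_1$-saturated model of ACVF, and $\CM$ is a non-locally modular strongly minimal definable $\CK$-relic in a countable language. We put $d=\dim M\geq 1$.} We fix a countable $\CK_0\prec\CK$ over which $\CM$ is defined. We name the elements of $K_0$ in $\CK$, and the elements of $M_0=M(K_0)$ in $\CM$.
\end{assumption}

\subsection{Notational Conventions}
Tuples are finite. The symbols $\acl$, $\dim$, $\tp$, $\equiv$ and the words \emph{generic} and \emph{independent} refer to $\CK$. By quantifier elimination, $\acl(A)$ is the algebraic closure of the field $K_0(A)$, and $\dim$ is transcendence degree. We write $\loc(a/A)$ for the Zariski locus of $a$ over $\acl(A)$. It is an irreducible variety of dimension $\dim(a/A)$, and it is smooth at $a$.

The symbols $\rk$ and $\aclm$, and words prefixed by $\CM$, refer to $\CM$. All $\CM$-independent $n$-tuples from $M$ have the same $\CM$-type. A \emph{circuit} is an $\CM$-dependent tuple from $M$ whose proper subtuples are all $\CM$-independent. Since $\CM_0\prec\CM$, the structure $\CM$ weakly eliminates imaginaries. We let $\Cb(a/A)$ denote a tuple from $M$ which is $\CM$-interalgebraic with the canonical base of the strong $\CM$-type of $a$ over $A$.

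\subsection{Coherence}
For tuples and parameters from $M$ we have $\aclm\subset\acl$, and so
\[\dim(a/A)\leq d\cdot\rk(a/A).\]
We call $a$ \emph{coherent over $A$} if equality holds, and omit $A$ when it is empty. The following will be used without comment.

\begin{lemma}
Let $a$ be coherent over $A$.
\begin{enumerate}
\item If $b,c$ are tuples from $\aclm(Aa)$, then $b$ is coherent over $Ac$.
\item If $b$ is coherent over $A$ and independent from $a$ over $A$, then $ab$ is coherent over $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $\dim(a/A)=\dim(c/A)+\dim(b/Ac)+\dim(a/Abc)$, and likewise for rank. Each summand satisfies the displayed inequality, so each satisfies it with equality. For (2), $\dim(ab/A)=d\rk(a/A)+d\rk(b/A)\geq d\rk(ab/A)$.
\end{proof}

Thus, inside the $\CM$-algebraic closure of a coherent tuple, the two structures agree about algebraicity and independence.

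\subsection{Flags}

\begin{lemma}\label{L: flag}
Suppose that $\rk(p/s)=1$ and that $s$ is $\CM$-interalgebraic with $\Cb(p/s)$. Let $B\subset M$. If neither $p$ nor $s$ lies in $\aclm(B)$, then $p$ and $s$ are $\CM$-dependent over $B$. In particular, if $\rk(p/B)\leq1$, then $s\in\aclm(B)$ or $p\in\aclm(Bs)$.
\end{lemma}
\begin{proof}
If $p$ and $s$ are $\CM$-independent over $B$, then $\rk(p/Bs)=\rk(p/B)\geq1$. So the $\CM$-type of $p$ over $Bs$ forks neither over $s$ nor over $B$. Its canonical base is therefore $\CM$-interalgebraic with $s$ and lies in $\aclm(B)$.
\end{proof}

Non-local modularity means that there is an almost faithful family of plane curves of rank $2$, which we may take to be defined over $M_0$. A generic point on a generic member of this family gives $p,s\in M^2$ as in the lemma, with $\rk(s)=2$. We fix one such pair.

\begin{definition}
A \emph{flag} is a pair having the same $\CM$-type as $(p,s)$.
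\end{definition}

Lemma \ref{L: flag} with $B=\emptyset$ gives $\rk(p)=2$. So $\rk(ps)=3$ and $\rk(s/p)=1$. The four entries of a flag form a circuit: if an entry $e$ of one of $p,s$ were $\CM$-algebraic over the other, then $p$ and $s$ would be $\CM$-independent over $e$, against the lemma. Hence any three $\CM$-independent elements can be completed to a flag. In particular, coherent flags exist.

\section{Infinitesimal Points}\label{S: infinitesimal}

Let $K^*=K((\epsilon^{\mathbb R}))$ be the field of Hahn series. It is algebraically closed, has infinite transcendence degree over $K$, and is complete for the real valuation $\ord$. Let $\CO$ be the valuation ring of $\ord$. For tuples $a$ from $K^*$ and $\hat a$ from $K$, write $a\approx\hat a$ if all coordinates of $a-\hat a$ have positive order. We then say that $a$ is \emph{near} $\hat a$.

Extend $v$ to $K^*$ by sending a series with leading term $c\epsilon^r$ to $(r,v(c))$, ordered lexicographically. By model completeness we obtain elementary extensions $\CK^*\succ\CK$ and $\CM^*\succ\CM$.

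\begin{lemma}\label{L: near}
Let $A\subset K$ and $a\approx\hat a$.
\begin{enumerate}
\item If $a\in\loc(\hat a/A)$, or if $\dim(a/A)\leq\dim(\hat a/A)$, then $a\equiv_A\hat a$.
\item Suppose $a\equiv_A\hat a$. Let $\hat b$ be a tuple from $K$, and let $D\subset K^*$ be finite. Then there is $b\approx\hat b$ such that $ab\equiv_A\hat a\hat b$ and $b$ is independent from $D$ over $Aa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We always have $\loc(\hat a/A)\subset\loc(a/A)$, so either hypothesis makes the two loci equal. If a polynomial $f$ over $K$ has $f(\hat a)\neq0$, then $f(\hat a)$ is the leading term of $f(a)$, and $v(f(a))=v(f(\hat a))$. Now use quantifier elimination.

(2) Note that $a$ and $\hat a$ have the same locus over $\acl(A)$, since it contains $\hat a$ and the dimensions agree. By induction we may assume that $\hat b$ is a single element. If it is transcendental over $\acl(A\hat a)$, let $b=\hat b+\delta$, where $\delta\approx0$ is transcendental over $K(a,D)$. Otherwise, let $m(\hat a,Y)$ be its monic minimal polynomial over $\acl(A)(\hat a)$. Then $m(a,Y)\in\CO[Y]$ is monic and reduces to $m(\hat a,Y)$, so it has a root $b\approx\hat b$. In both cases $ab\in\loc(\hat a\hat b/A)$, and (1) applies.
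\end{proof}

\begin{lemma}\label{L: lift}
Let $V$ be an affine algebraic set over $K$, and let $P\in V(K)$.
\begin{enumerate}
\item Let $f:V\to S$ be a morphism to an irreducible affine variety which is smooth at $f(P)$. Suppose that $\dim_PV\geq\dim S$ and that $P$ is isolated in its fiber. Then every point of $S(K^*)$ near $f(P)$ is the image of a point of $V(K^*)$ near $P$.
\item If $V$ is irreducible, then some point of $V(K^*)$ near $P$ is generic in $V$ over $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $R\to R'$ be the map between the completed local rings at $f(P)$ and $P$. It is finite because $P$ is isolated in its fiber \cite[Theorem 8.4]{Mat}. It is injective because $R$ is a domain and $\dim R'\geq\dim R$. Since $\CO$ is complete, a point near $f(P)$ defines a $K$-homomorphism $R\to\CO$. This extends to a homomorphism $R'\to K^*$, whose image is integral over $\CO$ and hence lies in $\CO$. Its reduction $R'\to K$ must be the residue map. So it defines the required point near $P$.

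(2) Apply (1) to a Noether normalization $f:V\to\mathbb A^r$ and a point near $f(P)$ whose coordinates are algebraically independent over $K$.
\end{proof}

\section{Detection of Closures}\label{S: closures}

\begin{assumption}
\textbf{In this section $a\in(M^*)^n$ is near $\hat a\in M^n$, and each entry $\hat a_i$ is generic in $M$.} By Lemma \ref{L: near}(1), each $a_i$ is then generic too.
\end{assumption}

\begin{theorem}\label{T: closure}
We have $\rk(\hat a)\leq\rk(a)$. The inequality is strict if there are $i,j$ with $\hat a_i=\hat a_j$ and $a_i\neq a_j$.
\end{theorem}

\subsection{The Main Argument}

\begin{proposition}\label{P: circuit}
If $a$ is a circuit and $\rk(\hat a)\geq n-1$, then $\hat a$ is a circuit.
\end{proposition}
\begin{proof}
For $s=(s_1,\dots,s_n)$ with each $s_i\in(M^*)^2$, let $I(s)$ be the set of all $(w,x)\in M^*\times(M^*)^n$ such that $x$ has the same $\CM$-type as $a$, and each $((w,x_i),s_i)$ is a flag.

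Suppose $\rk(s)=2n$ and $(w,x)\in I(s)$. Then
\[2n\leq\rk(wxs)\leq\rk(wx)+n\leq2n.\]
So $(w,x)\in\aclm(s)$ and $w\notin\aclm(x)$. The same holds in every elementary extension, so $I(s)$ is finite by compactness. All $s$ of rank $2n$ have the same $\CM$-type, so the size $N$ of $I(s)$ is the same for all of them. We will compare two such sets, using the following criterion.

\begin{claim}\label{C: generic}
Let $b\in(M^*)^n$ have rank at least $n-1$, and let $z\notin\aclm(b)$. If each $((z,b_i),s_i)$ is a flag and $\rk(s/zb)=n$, then $\rk(s)=2n$.
\end{claim}
\begin{proof}
We may assume that $b'=(b_2,\dots,b_n)$ is $\CM$-independent. Put $s'=(s_2,\dots,s_n)$. Then $\rk(zb's')=n+(n-1)$, and $b'\in\aclm(zs')$. So $\rk(s')=2n-2$ and $z\notin\aclm(s')$. Also $\rk(s_1/s'zb_1)=1$. Lemma \ref{L: flag}, applied to the flag $((z,b_1),s_1)$ over $s'$, now gives $\rk(s_1/s')=2$.
\end{proof}

Let $\hat z\in M$ be generic over $\hat a$. Put $A=\hat z\hat a$ and $\hat p_i=(\hat z,\hat a_i)$. Choose flags $(\hat p_i,\hat s_i)$ in $M$ so that the first entries of $\hat s_1,\dots,\hat s_n$ are independent generics over $A$. Then each of these flags is coherent, and $\hat s$ is coherent of rank $n$ over $A$.

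By Lemma \ref{L: near}(2), choose $z\approx\hat z$ generic in $M^*$ over $a$. Lemma \ref{L: near}(1) gives $(z,a_i)\equiv\hat p_i$. By Lemma \ref{L: near}(2) again, choose successively $s_i\approx\hat s_i$ with $za_is_i\equiv\hat p_i\hat s_i$ and $\dim(s_i/zas_1\dots s_{i-1})=d$. Then $\rk(s/za)=n$. By Claim \ref{C: generic}, both $s$ and $\hat s$ have rank $2n$. So
\[|I(s)|=|I(\hat s)|=N,\qquad (z,a)\in I(s),\]
and all points of $I(\hat s)$ have their entries in $M$.

For the next two claims fix $(w,x)\in I(\hat s)$, and put $p_i=(w,x_i)$.

\begin{claim}\label{C: fixed}
If $w\in\aclm(A)$, then $\hat a$ is a circuit.
\end{claim}
\begin{proof}
Each $x_i$ lies in $\aclm(A\hat s_i)$. Since $x$ is a circuit, $x_i$ is also $\CM$-algebraic over $A$ and the $\hat s_j$ with $j\neq i$. The $\hat s_j$ are $\CM$-independent over $A$, so $p_i\in\aclm(A)$. Hence $\rk(\hat s_i/\hat p_ip_i)=1=\rk(\hat s_i/\hat p_i)$. Lemma \ref{L: flag}, applied to $(p_i,\hat s_i)$ over $\hat p_i$, gives $p_i\in\aclm(\hat p_i)$. Both pairs have rank $2$, so they are $\CM$-interalgebraic. For every non-empty $J\subset\{1,\dots,n\}$ it follows that
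\[1+\rk(\hat a_J)=\rk(\hat z\hat a_J)=\rk(wx_J)=1+\rk(x_J).\qedhere\]
\end{proof}

\begin{claim}\label{C: moving}
If $w\notin\aclm(A)$, then some point of $I(s)$ is near $(w,x)$.
\end{claim}
\begin{proof}
By Lemma \ref{L: flag}, $p_i$ and $\hat s_i$ are $\CM$-dependent over $A$, so $\hat s_i\in\aclm(Ap_i)$. Thus $wx$ and $\hat s$ are $\CM$-interalgebraic over $A$, and $\dim(wx/A)=nd$. As $\rk(wx)=n$, the tuple $wx$ is coherent and independent from $A$. Hence $\dim(p_i/A)=2d$, and $\dim(p_i/A\hat s_i)=d$. Since $\dim(\hat s_i)=2d$, we get $\dim(p_i\hat s_i)=3d$.

Let $V$ be the algebraic set of all $(w',x',s')$ such that
\[(w',x')\in\loc(wx)\quad\text{and}\quad(w',x_i',s_i')\in\loc(p_i\hat s_i)\ \text{ for all }i.\]
It contains $P=(w,x,\hat s)$. It is the fiber product of $\loc(wx)$ and $\prod_i\loc(p_i\hat s_i)$ over $\prod_i\loc(p_i)$, and the last variety is smooth at the image of $P$. So
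\[\dim_PV\geq nd+3nd-2nd=2nd.\]
The set $V$ projects to $S=\prod_i\loc(\hat s_i)$, which has dimension $2nd$ and is smooth at $\hat s$.

By Lemma \ref{L: near}(1), every $(w',x',s')\in V(K^*)$ near $P$ has $(w',x')\in I(s')$. All points of $I(\hat s)$ are $K$-rational, so Lemma \ref{L: lift}(2) shows that $P$ is isolated in its fiber over $S$. Now apply Lemma \ref{L: lift}(1) to $s\in S(K^*)$.
\end{proof}

Suppose that $\hat a$ is not a circuit. By the last two claims, each of the $N$ points of $I(\hat s)$ has a point of $I(s)$ near it. The point $(z,a)\in I(s)$ is near $(\hat z,\hat a)$, which does not belong to $I(\hat s)$. So $|I(s)|>N$, a contradiction.
\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{T: closure}]
By Proposition \ref{P: circuit}, if a subtuple $\hat a_J$ is $\CM$-independent, then $a_J$ contains no circuit. This gives the inequality.

Suppose that the ranks are equal and that $\hat a_i=\hat a_j$ with $i\neq j$. Choose $J\ni i$ so that $\hat a_J$ is an $\CM$-basis of $\hat a$. Then $a_J$ is an $\CM$-basis of $a$, so there is a circuit $a_{J'}$ with $j\in J'\subset J\cup\{j\}$. Since $\rk(\hat a_{J'})\geq|J'|-1$, the tuple $\hat a_{J'}$ is also a circuit. This forces $J'=\{i,j\}$. Therefore $\dim(a_ia_j)\leq d=\dim(\hat a_i\hat a_j)$, and Lemma \ref{L: near}(1) gives $a_i=a_j$.
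\end{proof}

\section{The Dimension of $M$}\label{S: dimension}

\begin{fact}[Hartshorne \cite{Har}; see {\cite[Theorem 18.12]{Eis}}]\label{F: Hartshorne}
Let $W$ be defined around a point $P$ by $r$ equations in a smooth variety of dimension $n+r$. Suppose that all irreducible components of $W$ through $P$ have dimension $n$. If these components are divided into two non-empty classes, then some member of the first class meets some member of the second in a set of dimension $n-1$ at $P$.
\end{fact}

\begin{theorem}\label{T: dimension}
$d=1$.
\end{theorem}
\begin{proof}
Let $(p_0,s_0)$ be a coherent flag. Put $C=\loc(p_0s_0)$, $X=\loc(p_0)$ and $T=\loc(s_0)$. These have dimensions $3d$, $2d$ and $2d$. Consider
\[W=\{(p,p',s,s'):(p,s),\,(p,s'),\,(p',s),\,(p',s')\in C\}\]
and its point $P=(p_0,p_0,s_0,s_0)$. We can view $W$ as the subset of $C^4$ given by two diagonal conditions in $X$ and two in $T$. Around $P$ it is thus defined by $8d$ equations in a smooth variety of dimension $12d$.

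Call a point of $W$ \emph{good} if its four pairs all realize $\tp(p_0s_0)$. By Lemma \ref{L: near}(1), a point of $W$ near a good point is good. A good point has rank at most $4$: by Lemma \ref{L: flag}, either $s'\in\aclm(s)$ or $p,p'\in\aclm(ss')$. By Lemma \ref{L: lift}(2), every component of $W$ through $P$ therefore has dimension at most $4d$, and so exactly $4d$.

The subsets $\{p=p'\}$ and $\{s=s'\}$ of $W$ are $C\times_XC$ and $C\times_TC$. Each has dimension at least $4d$ at $P$, and their intersection has dimension $3d$. So some component of $W$ through $P$ lies in $\{p=p'\}$, and some other does not. Fact \ref{F: Hartshorne} gives a component $V\not\subset\{p=p'\}$ and an irreducible $Z\subset V\cap\{p=p'\}$ of dimension $4d-1$ through $P$. Both are defined over $K_0$.

By Lemma \ref{L: lift}(2), $Z$ has a good generic point in $K^*$. By saturation it has a good point $\hat Q$ in $K$ with $\dim(\hat Q)=4d-1$. Let $Q\approx\hat Q$ be generic in $V$. Then $Q$ is good, so $\rk(Q)\leq4$. We have $p\neq p'$ in $Q$ and $p=p'$ in $\hat Q$, so Theorem \ref{T: closure} gives $\rk(\hat Q)\leq3$. Thus $4d-1\leq3d$.
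\end{proof}

\section{Slopes and Codes}\label{S: slopes}

Every element of $M$ is now either generic or in $M_0$. A \emph{coordinate} of a generic $x\in M$ is an element $\xi\in K$ with $\acl(\xi)=\acl(x)$. Below, $q$ stands for a power of the characteristic, with $q=1$ in characteristic zero.

\subsection{Slopes}

\begin{definition}
Let $\theta=(\theta_1,\dots,\theta_n)$ be a minimal algebraically dependent tuple over $\acl(c)$, and let $R$ be the irreducible polynomial over $\acl(c)$ vanishing at $\theta$. We call $\theta$ \emph{smooth over $c$} if every partial derivative $R_i$ is non-zero at $\theta$. The \emph{slope} of a smooth pair is $-R_1(\theta)/R_2(\theta)$.
\end{definition}

We record four elementary properties.
\begin{enumerate}
\item[(S1)] If $R_i(\theta)=0$, then $R_i=0$, so $R$ is a polynomial in a $q$th power of its $i$th variable, with $q>1$. Hence $\theta$ becomes smooth when each such $\theta_i$ is replaced by a suitable $\theta_i^{q_i}$.
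\item[(S2)] If $(\xi^q,\eta^q)$ is smooth over $c$ with slope $\alpha$, then $(\xi,\eta)$ is smooth over $c$ with slope $\alpha^{1/q}$.
\item[(S3)] If $(\theta_1,\theta_2,\theta_3)$ is smooth over $c$, then $(\theta_1,\theta_2)$ is smooth over $c\theta_3$ with slope $-R_1(\theta)/R_2(\theta)$.
\item[(S4)] Let $L$ be the separable closure of $\acl(c)(\xi,\eta)$, where $\dim(\xi\eta/c)=2$. Then $\Omega_{L/\acl(c)}$ has basis $d\xi,d\eta$. Suppose $\theta_1,\theta_2,\theta_3\in L$ have pairwise linearly independent differentials. Any two of them are then a separating transcendence basis, so the triple is smooth over $c$. If $d\theta_2=\lambda\,d\theta_1+\mu\,d\theta_3$, then (S3) shows that $\lambda$ is the slope of $(\theta_1,\theta_2)$ over $c\theta_3$.
\end{enumerate}

\subsection{Finding Codes}

A \emph{code} for $\alpha\in K$ over $B$ is a tuple $b$ from $M$ with $\acl(Bb)=\acl(B\alpha)$.

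\begin{proposition}\label{P: codes}
Let $Bc$ be a coherent tuple from $M$. Let $x,y$ be entries of $B$, with coordinates $\xi,\eta$ that form a smooth pair over $c$. Then the slope $\alpha$ of this pair has a code over $B$ in $\aclm(Bc)$.
\end{proposition}
\begin{proof}
We may assume that $\alpha\notin\acl(B)$. By coherence, $\rk(xy/c)=1$. Replacing $c$ by $\Cb(xy/c)$ does not change the curve $\Gamma=\loc(\xi\eta/c)$, so we may assume that Lemma \ref{L: flag} applies to $((x,y),c)$. Put $r=\rk(c/B)=\dim(c/B)$. Since $\alpha\in\acl(Bc)$, we have $r\geq1$ and $\dim(c/B\alpha)=r-1$.

\begin{claim}\label{C: tangent}
If $c'$ in $M$ realizes $\tp(c/\acl(B\alpha))$, then $\rk(c'/Bc)<r$.
\end{claim}
\begin{proof}
Write $R^f(X,Y)$ for the polynomial with coefficient tuple $f$. Choose $f'$ in $\acl(c')$ so that $R^{f'}$ is an irreducible equation of $\loc(\xi\eta/c')$. Let $S=\loc(c'f'/B)$, which has dimension $r$. The variety $\Gamma\times S$ is smooth at $P=(\xi,\eta,c',f')$, and $X-\xi$ is a local equation for the divisor $E=\{(\xi,\eta)\}\times S$.

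The function $R^f(X,Y)$ on $\Gamma\times S$ vanishes on $E$, because $\xi,\eta\in\acl(B)$. So it equals $(X-\xi)G$, with $G$ regular at $P$. Differentiating along $\Gamma$ gives
\[G|_E=R^f_1(\xi,\eta)+\alpha R^f_2(\xi,\eta).\]
This vanishes at $P$, since the slope of $(\xi,\eta)$ over $c'$ is $\alpha$. It does not vanish identically. Otherwise the function $-R^f_1(\xi,\eta)/R^f_2(\xi,\eta)$ on $S$, which is defined over $\acl(B)$, would be constant with value $\alpha\notin\acl(B)$.

So the hypersurface $G=0$ passes through $P$ and does not contain $E$. By Lemma \ref{L: lift}(2) it has a point $(\xi^*,\eta^*,c^*,f^*)\approx P$ with $\xi^*\neq\xi$. Lemma \ref{L: near} gives $c^*f^*\equiv_Bc'f'$, and provides $(x^*,y^*)\approx(x,y)$ with
\[x^*y^*\xi^*\eta^*\equiv_cxy\xi\eta.\]
Here $x^*\neq x$, since $\xi^*\in\acl(x^*)$ is not in $K$. As $R^{f^*}(\xi^*,\eta^*)=0$, we have
\[\dim(x^*y^*c^*)\leq\dim(c^*)+1=\dim(xyc').\]
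So $x^*y^*c^*\equiv xyc'$ by Lemma \ref{L: near}(1). Thus $(x^*,y^*)$ is a second point common to the curves with parameters $c$ and $c^*$.

By Lemma \ref{L: flag}, either $c^*\in\aclm(c)$ or $x^*y^*\in\aclm(cc^*)$. In both cases $\rk(c^*x^*y^*/Bc)\leq r$. Apply Theorem \ref{T: closure} to
\[Bcc^*x^*y^*\approx Bcc'xy,\]
discarding any entries that lie in $M_0$. The entry $x^*$ collides with the entry $x$ of $B$. So $\rk(Bcc')<\rk(Bc)+r$.
\end{proof}

Choose realizations $c',c''$ of $\tp(c/\acl(B\alpha))$ so that $c,c',c''$ are independent over $B\alpha$. The claim applies equally with $c''$ in place of $c$. So $\rk(c'/Bc)$ and $\rk(c'/Bc'')$ are at most $r-1$, while
\[\rk(c'/Bcc'')\geq\dim(c'/Bcc'')=r-1.\]
Hence all three ranks equal $r-1$, and $b=\Cb(c'/Bcc'')$ lies in $\aclm(Bc)\cap\aclm(Bc'')$. By the independence of $c$ and $c''$ we get $b\in\acl(B\alpha)$. Since $\rk(c'/B)=r$, we have $b\notin\aclm(B)$, and so $b\notin\acl(B)$ by coherence. By exchange, $b$ is a code for $\alpha$.
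\end{proof}

\section{Interpreting a Field}\label{S: field}

\subsection{Slopes that Vary}
We first find a curve whose slope at a point is not algebraic over that point. This is the only place where positive characteristic calls for an argument.

\begin{lemma}\label{L: vary}
There are a coherent tuple $xyzc$, an entry $e$ of $c$, coordinates $\xi,\eta,\zeta$ of $x,y,z$, and a power $q$, such that:
\begin{enumerate}
\item $(\xi,\eta,\zeta)$ is smooth over $e$.
\item $(\xi^q,\zeta)$ is smooth over $c$, and its slope $\alpha$ is not in $\acl(xz)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $((x,y),s)$ be a coherent flag. Let $s'=(e,z)$ realize $\tp(s/\acl(xy))$, independently from $s$ over $xy$, and put $c=(s,e)$. The tuple $xyss'$ is coherent of rank $4$. Since $e\notin\acl(xys)$, we have $\rk(cx)=4$. Lemma \ref{L: flag} gives $xy\in\aclm(ss')$, so also $\rk(cz)=4$. Thus $x$ and $z$ are non-algebraic and interalgebraic over $c$.

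A flag is a circuit, so by (S1) we can choose coordinates satisfying (1). By (S3), the pair $(\xi,\eta)$ is smooth over $s'$, and hence also over $s$. Write the branches at $(\xi,\eta)$ of its loci over $s$ and over $s'$ as
\[(\xi+X,\ \eta+\phi(X))\quad\text{and}\quad(\xi+X,\ \eta+\psi(X)),\]
where $\phi=\sum\phi_nX^n$ and $\psi=\sum\psi_nX^n$ have no constant term. We have $\phi_n\in\acl(xys)$ and $\psi_n\in\acl(xys')$, and these two elements are conjugate over $\acl(xy)$.

Write the surface $\loc(\xi\eta\zeta/e)$ formally as $(\xi+X,\eta+Y,\zeta+Z(X,Y))$. The third coordinate is constant along the branch over $s'$, that is, $Z(X,\psi(X))=0$. So $Z=(Y-\psi(X))U$ for a power series $U$. By (1), $\lambda=U(0,0)$ is non-zero, and it lies in $\acl(xys')$. The expansion of $\zeta$ along the locus over $c$ is therefore
\[\zeta+Z(X,\phi(X))=\zeta+(\phi(X)-\psi(X))\,U(X,\phi(X)).\]

On the other hand, $\eta$, and hence $\zeta$, is separable over $\acl(c)(\xi)$. By (S1) there is $q$ such that $(\xi^q,\zeta)$ is smooth over $c$, say with slope $\alpha\neq0$. As $(\xi+X)^q=\xi^q+X^q$, the same expansion begins with $\zeta+\alpha X^q$. Comparing leading terms,
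\[\alpha=\lambda(\phi_q-\psi_q).\]
In particular $\phi_q\neq\psi_q$, so $\phi_q\notin\acl(xy)$ by conjugacy. By independence, $\phi_q\notin\acl(xys')$. This last field contains $\lambda$, $\psi_q$ and $\acl(xz)$, which proves (2).
\end{proof}

Composing with such a curve in each of two variables gives a surface whose partial derivatives vary independently.

\begin{lemma}\label{L: surface}
There is a coherent tuple $xyzg$, with coordinates $(\xi,\eta,\zeta)$ of $x,y,z$ that are smooth over $g$, such that the coefficients of $d\zeta=a\,d\eta+b\,d\xi$ over $\acl(g)$ satisfy $\dim(ab/xyz)=2$.
\end{lemma}
\begin{proof}
Start with the data of Lemma \ref{L: vary}. Let $z_1c_1\zeta_1\alpha_1$ realize $\tp(zc\zeta\alpha/\acl(x))$, independently from $yze$ over $x$. Then let $x_2c_2\xi_2\alpha_2$ realize $\tp(xc\xi\alpha/\acl(z))$, independently from $xyez_1c_1$ over $z$. Put $g=ec_1c_2$ and $D=xyzez_1x_2$. The tuple $Dg$ is coherent. Since $c$ is independent from $x$ and from $z$, we have $\dim(xz/g)=2$.

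Let $\theta_1=\zeta_1^{1/q}$ and $\theta_2=\xi_2^q$, which are coordinates of $z_1$ and $x_2$. By (S2), the pair $(\xi,\theta_1)$ is smooth over $c_1$ with slope $\alpha_1^{1/q}$. The pair $(\theta_2,\zeta)$ is smooth over $c_2$ with slope $\alpha_2$. So over $\acl(g)$ we have
\[d\eta=\mu\,d\xi+\nu\,d\zeta=\mu\alpha_1^{-1/q}\,d\theta_1+\nu\alpha_2\,d\theta_2,\]
where $\mu,\nu$ are non-zero elements of $\acl(xyze)$. Now $\alpha_1\notin\acl(xz_1)$ and $\alpha_2\notin\acl(x_2z)$. The two independence conditions upgrade these to $\alpha_1\notin\acl(D)$ and $\alpha_2\notin\acl(Dc_1)$. As $\alpha_1\in\acl(Dc_1)$, the two coefficients on the right are algebraically independent over $\acl(D)$. By (S4), the tuple $z_1x_2yg$, with coordinates $(\theta_1,\theta_2,\eta)$, is as required.
\end{proof}

\subsection{The Field Configuration}
The next fact combines Hrushovski's group configuration theorem \cite[Theorem 5.4.5]{Pil} with his classification of groups acting on strongly minimal sets \cite[Theorem 3.27]{Poi}.

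\begin{fact}\label{F: configuration}
Let $h_1,h_2,h_3,u_1,u_2,u_3$ be tuples from $M$. Call $\{h_1,h_2,h_3\}$, and the triples $\{h_i,u_j,u_k\}$ with $\{i,j,k\}=\{1,2,3\}$, the lines. Suppose that the following hold in $\CM$ over a set $B$:
\begin{enumerate}
\item Each $h_i$ has rank $2$, each $u_i$ has rank $1$, and every triple which is not a line is independent.
\item Each $h_i$ is algebraic over the other two. On a line $\{h_i,u_j,u_k\}$, the tuples $u_j$ and $u_k$ are interalgebraic over $h_i$.
\item On a line $\{h_i,u_j,u_k\}$, the tuple $h_i$ is interalgebraic with $\Cb(u_ju_k/Bh_i)$.
\end{enumerate}
Then $\CM$ interprets a strongly minimal algebraically closed field.
\end{fact}

\begin{theorem}\label{T: field}
$\CM$ interprets a strongly minimal algebraically closed field.
\end{theorem}
\begin{proof}
Take the data of Lemma \ref{L: surface}. Let $z_ig_i\zeta_ia_ib_i$, for $i=1,2,3$, be independent realizations of $\tp(zg\zeta ab/\acl(xy))$. From now on let $g=g_1g_2g_3$, and put $B=xyz_1z_2z_3$. Then $Bg$ is coherent, $\dim(xy/g)=2$, and the six elements $a_i,b_i$ are algebraically independent over $\acl(B)$. Over $\acl(g)$, the five differentials
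\[d\xi,\qquad d\eta,\qquad d\zeta_i=a_i\,d\eta+b_i\,d\xi\quad(i=1,2,3)\]
are pairwise linearly independent.

Express any one of them in terms of two others. By (S4), each coefficient is the slope of a smooth pair of coordinates of entries of $B$, taken over $g$ together with a third entry of $B$. By Proposition \ref{P: codes}, \emph{each such coefficient has a code over $B$ in $\aclm(Bg)$.}

Put $t=-b_3/a_3$, $a_0=a_2/a_1$ and $b_0=b_2-a_0b_1$. Then
\begin{align*}
d\zeta_2&=a_0\,d\zeta_1+b_0\,d\xi,\\
d\eta&=a_3^{-1}\,d\zeta_3+t\,d\xi,\\
d\zeta_i&=a_ia_3^{-1}\,d\zeta_3+(a_it+b_i)\,d\xi\qquad(i=1,2).
\end{align*}
So the nine elements $a_0,b_0,a_1,b_1,a_2,b_2,t,a_1t+b_1,a_2t+b_2$ have codes.

For $i=1,2$, let $\gamma_i$ be the affine map $T\mapsto a_iT+b_i$, identified with its pair of coefficients. Let $\gamma_3=\gamma_2\gamma_1^{-1}$, whose coefficients are $(a_0,b_0)$. Put $t_3=t$, $t_2=\gamma_1(t)$ and $t_1=\gamma_2(t)$. Since $\dim(\gamma_1\gamma_2t/B)=5$, the $\gamma_i$ and $t_i$ form the standard configuration of the affine group acting on the line. They satisfy (1) and (2) of Fact \ref{F: configuration} in the sense of $\CK$.

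Let $h_i$ consist of codes for the two coefficients of $\gamma_i$, and let $u_i$ be a code for $t_i$, all in $\aclm(Bg)$. By coherence, these tuples satisfy (1) and (2) in $\CM$. For (3), let $e=\Cb(u_ju_k/Bh_i)\in\aclm(Bh_i)$. Then $\rk(u_ju_k/Be)=1$, so $\dim(t_jt_k/Be)=1$. Hence $\loc(t_jt_k/Be)$ equals $\loc(t_jt_k/Bh_i)$, which is the graph of $\gamma_i$ or of its inverse. So $\gamma_i\in\acl(Be)$, and $h_i\in\aclm(Be)$ by coherence.
\end{proof}

\section{Proofs of the Main Theorems}\label{S: main}

\begin{fact}[Hrushovski and Rideau-Kikuchi \cite{HR}]\label{F: fields}
An infinite field interpretable in an algebraically closed valued field is definably isomorphic to the valued field or to the residue field.
\end{fact}

\begin{proof}[Proof of Theorem \ref{T: main}]
The conclusions descend from elementary extensions, since the parameters in them can be quantified away. So we may assume that $\CK$ is $\aleph_1$-saturated. The reduct of $\CM$ to one family of curves witnessing non-local modularity satisfies Assumption \ref{A: setting}, once constants are named. By Theorems \ref{T: dimension} and \ref{T: field}, $\dim M=1$ and $\CM$ interprets an infinite field $F$ of Morley rank one. Fields of finite Morley rank are connected, so $F$ is strongly minimal in the full structure $\CM$.

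By weak elimination of imaginaries, a cofinite subset of $F$ is in definable finite correspondence with an infinite subset of $M$. Finite subsets of $K^m$ are coded by tuples from $K$, so some $\CK$-definable map $F\to K$ has infinite image. That image contains two disjoint balls, so $F$ is not strongly minimal in the sense of $\CK$. The residue field is. By Fact \ref{F: fields}, $F$ is definably isomorphic to $K$.

For the last assertion, identify $F$ with $K$, and let $X\subset K^n$ be $\CM$-definable. We must show that $X$ is constructible. By Noetherian induction, it suffices to rule out an irreducible variety $Z$ in which both $Z\cap X$ and $Z\setminus X$ are Zariski dense. Each of these sets would contain a generic point of $Z$, over parameters defining $X$ and $Z$. Join these two points by an irreducible curve $Y\subset Z$ \cite[\S 6]{Mum}. By Lemmas \ref{L: lift}(2) and \ref{L: near}(1), both $Y\cap X$ and $Y\setminus X$ are infinite.

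Choose $P\in Y\cap X$ generic over parameters defining $X$ and $Y$. By Riemann--Roch, there is a non-constant rational function $h$ on the smooth projective model of $Y$ whose only pole is $P$. The set $h(Y\setminus X)$ is infinite and $\CM$-definable, hence cofinite. So in $\CK^*$ there is $Q\in Y\setminus X$ with $h(Q)=\epsilon^{-1}$. In the projective model $Q$ specializes to a pole of $h$, so $Q\approx P$. Lemma \ref{L: near}(1) now gives $Q\in X$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Corollary]
By elimination of imaginaries, we may assume that the universe is a subset of some $K^m$. After passing to an elementary extension, we may equip $K$ with a non-trivial valuation. Theorem \ref{T: field} then provides an infinite interpretable field. It is definably isomorphic to $K$ in the pure field language by \cite[Theorem 4.15]{Poi}.
\end{proof}

\end{document}
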